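\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\CA}{\mathcal A}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CI}{\mathcal I}
\newcommand{\CR}{\mathcal R}
\newcommand{\CY}{\mathcal Y}
\newcommand{\Zc}{\check Z}

\begin{document}

\title[Clover calculus for arbitrary $3$--manifolds]
{Clover calculus for arbitrary $3$--manifolds\\
via degenerate Gaussian integration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Auclair and Lescop expressed the bracket of $n$ disjoint Lagrangian-preserving
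surgeries in a homology $3$--sphere as an explicit combination of Jacobi
diagrams. We extend their formula, with integer coefficients, to every compact
oriented $3$--manifold $M$. We then find all the rational relations between the
diagrams that occur, by constructing a universal finite type invariant for
arbitrary $3$--manifolds. If $\partial M$ is empty or connected, the brane
relations of Garoufalidis are complete. In general, each boundary component
contributes one more family of relations. The formula and the presentation both
extend to replacements of rational homology handlebodies. Over the integers,
the diagrammatic relations are shown to be incomplete at every odd prime.
\end{abstract}

\maketitle

\section{Introduction}

The theory of finite type invariants of homology $3$--spheres is due to Ohtsuki
\cite{Oht}. Goussarov and Habiro rebuilt it on Matveev's Borromean surgery,
which can be performed in any compact oriented $3$--manifold $M$
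\cite{GGP,Hbo}. Their construction attaches to $M$ a filtered abelian group,
whose graded quotient $\CG_n(M)$ governs the invariants of degree $n$. Over
$\QQ$, the group $\CG_n(S^3)$ is the space of trivalent graphs modulo AS and
IHX \cite{GGP,Le}. Auclair and Lescop \cite[Theorem 3.5]{AL} computed the class
in $\CG_n(S^3)$ of any $n$ disjoint Lagrangian-preserving surgeries
(LP--surgeries) from triple cup products, linking numbers and Rohlin
invariants.

Rational versions of these results are known for several other manifolds.
Lescop \cite{L1} and Massuyeau \cite{M2} proved splitting formulae in rational
homology spheres, and Moussard \cite{Mo} found the corresponding graded space.
Rational homology handlebodies are treated in \cite{CHM,M2}, and products of a
closed surface with an interval in \cite{HM}. In all these manifolds, closed
surfaces have zero intersection with curves. When they do not, Garoufalidis
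\cite{Ga} discovered additional relations, the \emph{brane relations}. He
deduced an upper bound for $\CG_n(M)\otimes\ZZ[1/2]$ and left lower bounds
open. The LMO invariant cannot provide them, as it reduces to classical
invariants when $b_1(M)>0$; see \cite{EV}. To our knowledge, no universal
finite type invariant was available for closed manifolds with $b_1>0$.

In this article, $M$ is arbitrary. Let $D$ consist of $n$ disjoint
LP--surgeries $(A_i,B_i)$ in $M$. We encode each pair by a sum $\Theta_i$ of
tripods, read off from the cup product of $A_i\cup-B_i$ and from the variation
of the Rohlin invariant. We glue \emph{some} of the legs of
$\Theta_1\sqcup\dots\sqcup\Theta_n$ by means of a linking pairing, and we
colour the other legs by their homology classes in $M$. Call the result
$\langle D\rangle$. Theorem~\ref{formula} states that
$$\overline{[D]}=\Psi_n\langle D\rangle\quad\text{in }\CG_n(M),$$
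where $\Psi_n$ turns diagrams into surgeries. For a homology sphere, this is
the theorem of \cite{AL}.

Our main result, Theorem~\ref{main}, determines the kernel of
$\Psi_n\otimes\QQ$, and hence the space $\CG_n(M)\otimes\QQ$, for all $M$ and
$n$. The kernel is spanned by the brane relations and by one further family for
each boundary component. The latter is redundant if $\partial M$ is connected,
and it generalises the relation found in \cite{HM} for a closed surface times
an interval. The inverse of $\Psi_n$ is the degree $n$ part of a universal
finite type invariant $Z$. Theorem~\ref{rational} extends both the formula and
the presentation to replacements of rational homology handlebodies.

The proof of Theorem~\ref{formula} only uses known clover moves. The main work
is the construction of $Z$. We start from the Kontsevich integral of a surgery
link and follow the \AA rhus integral of Bar-Natan, Garoufalidis, Rozansky and
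Thurston \cite{BGRT}. The linking matrix is now degenerate, so that only some
of the variables can be integrated. Their integrations by parts then leave
remainders, and we show that these remainders are brane relations. Invariants
defined up to such an indeterminacy have precedents in the Chern--Simons
effective action of Cattaneo and Mn\"ev \cite{CM} and in Lescop's two-loop
invariant for $b_1=1$ \cite{L2}.

We do not determine the torsion of $\CG_n(M)$, which seems to be unknown even
for $S^3$; see \cite{FMS} for recent work on homology cylinders. The appendix
shows that the natural integral version of Theorem~\ref{main} is false, even
after inverting any fixed finite set of primes.

\section{Background}

All $3$--manifolds are compact, connected and oriented. Knots are oriented and
framed. Homology is integral unless otherwise stated. We fix a $3$--manifold
$M$, we set $H=H_1(M;\QQ)$, and we let $E\subset H$ be the image of
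$H_1(\partial M;\QQ)$.

\subsection{Jacobi diagrams}

A \emph{Jacobi diagram} is a finite graph with univalent vertices, called
\emph{legs}, and cyclically oriented trivalent vertices, simply called
\emph{vertices}. Unless otherwise stated, every component contains a vertex.
The \emph{degree} is the number of vertices, which is twice the degree used in
\cite{AL}. An edge is \emph{inner} if it does not end at a leg.

For an abelian group $V$, let $\CA_n(V)$ be generated by the degree $n$
diagrams with legs coloured by $V$, modulo multilinearity, AS, IHX and the
vanishing of diagrams with a looped edge. If $V$ is a $\QQ$--vector space, we
use rational coefficients. The product of diagrams is their disjoint union. The
tripod with colours $u,v,w$ is written $Y(u,v,w)$.

A \emph{marked} diagram $R$ has one uncoloured leg $*$. Colouring it by
$v\in V$ gives $R(v)$. For a linear form $u$ on $V$, set
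$$\partial_uR=\sum_x u(\text{colour of }x)\cdot(R\text{ with $*$ glued to }x),$$
where $x$ runs over the coloured legs. A \emph{forked} diagram $F$ has two
ordered uncoloured legs at a common vertex. Colouring the first one by $v$
gives a marked diagram $F(v)$, and we set $F(v,w)=F(v)(w)$.

For a symmetric bilinear form $C$ on $V$, let $\Delta_C$ be the sum of all ways
of gluing one unordered pair of coloured legs, weighted by $C$. These operators
commute, and $e^{\Delta_C}$ is the weighted sum over all partial pairings of
the coloured legs. With $R'=e^{\Delta_C}R$, we have
\begin{equation}\label{wick}
e^{\Delta_C}\partial_uR=\partial_uR',\qquad
e^{\Delta_C}\big(R(v)\big)=R'(v)+\partial_{C(v,\cdot)}R'.
\end{equation}

\subsection{LP--surgeries and the Goussarov--Habiro filtration}\label{filt}

An \emph{LP--pair} $(A,B)$ consists of two $3$--manifolds with the homology of
a handlebody, with boundaries identified in such a way that
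$H_1(\partial A)\to H_1(A)$ and $H_1(\partial A)\to H_1(B)$ have the same
kernel. If $A$ lies in the interior of $M$, the \emph{LP--surgery} replaces $A$
by $B$ and produces $M_{B/A}$. There is a unique isomorphism
$H_1(M_{B/A})\to H_1(M)$ that is the identity on curves outside $A$.

Let $\CY(M)$ be the set of manifolds $M'$ obtained from $M$ by a sequence of
LP--surgeries, each equipped with the resulting \emph{marking}
$H_1(M')\to H_1(M)$. They are considered up to oriented diffeomorphisms that fix
the boundary and respect the markings. Markings will be discarded in
Corollary~\ref{unmarked}.

An \emph{$n$--component LP--surgery} $D$ in $M'$ is a family of $n$ LP--pairs
$(A_i,B_i)$ with disjoint $A_i\subset M'$. For $J\subset\{1,\dots,n\}$, let
$D(J)$ be the subfamily indexed by $J$, and set
$$[D]=\sum_J(-1)^{\sharp J}M'_{D(J)}\in\ZZ\CY(M).$$
These \emph{brackets}, for all $M'\in\CY(M)$, generate $\CF_n(M)$. The class of
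$[D]$ in $\CG_n(M)=\CF_n(M)/\CF_{n+1}(M)$ is written $\overline{[D]}$. An
invariant has \emph{degree at most $n$} if it vanishes on $\CF_{n+1}(M)$.

The class $\overline{[D]}$ does not change if we first perform an LP--surgery
disjoint from $D$. Hence, if one component of $D$ is made of disjoint
LP--surgeries $X_1,\dots,X_k$, then $\overline{[D]}$ is the sum of the $k$
classes obtained by keeping a single $X_j$. This follows from
\begin{equation}\label{tele}
1-X_1\cdots X_k=\sum_jX_1\cdots X_{j-1}(1-X_j).
\end{equation}

\subsection{$Y$--graphs}

We use $Y$--graphs and $Y$--links as in \cite[Section 2.2]{AL}. Surgery on a
$Y$--graph is an LP--surgery. It is the surgery on a six-component link, made
of the three \emph{leaves} and of three $0$--framed \emph{inner} components.
The inner components form Borromean rings in a ball, and each of them clasps
one leaf. An orientation of the framing surface orients the three leaves and
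orders them cyclically, and reversing it reverses these four data. We write
$[M,G]$ for the bracket of a $Y$--link $G$. For every LP--pair $(A,B)$, there
is a $Y$--link $G\subset A$ with $A_G=B$ \cite[Lemma 4.11]{AL}.

Fix a spin structure on $M$. The \emph{parity} $f(l)\in\ZZ/2$ of a knot $l$ is
$0$ if its framing induces the bounding spin structure on $l$, and $1$
otherwise. In a homology sphere, it is the self-linking number mod $2$. It is
additive under band sums.

We use the following rules of \cite{GGP}; see also
\cite[Sections 4.2, 4.3 and Appendix A]{AL}. They come from identities between
surgeries inside handlebodies. They therefore hold in any $M$, as in
\cite[Section 2]{Ga}, and they respect markings.
\begin{itemize}
\item[(C0)] Let a framed link meet a genus one surface along an arc of its
boundary, with the surface framing. Pushing this arc across the surface has the
same effect as surgery on a $Y$--graph near the surface, whose leaves are a
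meridian of the arc and the cores of the two bands of the surface.
\end{itemize}
The class $\overline{[M,G]}$ of an oriented $Y$--link has the following
properties.
\begin{itemize}
\item[(C1)] It only depends on the cyclically ordered triples of leaves. It
vanishes if a leaf bounds a disc that misses the other leaves, and has framing
$0$ or $2$ with respect to this disc.
\item[(C2)] It is additive when a leaf is split as a band sum.
\item[(C3)] It vanishes if two leaves of one component form a $0$--framed Hopf
link in a ball that misses the other leaves.
\item[(C4)] Let $l,l'$ be leaves of one component. The class is unchanged if
$l'$ is replaced by its Dehn twist along $l$ on the surface in (C0). The new
leaf is homologous to $l'\pm l$ on this surface, and has parity
$f(l')+f(l)+1$.
\item[(C5)] It satisfies IHX, when edges are replaced by Hopf links as below.
\end{itemize}

\subsection{From Jacobi diagrams to the filtration}\label{psi}

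A \emph{diagram in $M$} is a Jacobi diagram $\Gamma$ whose legs are labelled by
disjoint knots in $M$. For each inner edge, put a positive $0$--framed Hopf
link in a small ball and assign one of its components to each end of the edge.
Each vertex now has three cyclically ordered knots. By (C1), this defines a
class $\Psi(\Gamma)\in\CG_n(M)$, where $n$ is the degree of $\Gamma$. Let $s$
denote a $1$--framed unknot in a small ball. The next lemma is the open brane
relation of \cite{Ga}, with its $2$--torsion term.

\begin{lemma}\label{leaf}
Let $R$ be a marked diagram in $M$ with labels $l_1,\dots,l_m$, and let $R_j$
be obtained by gluing $*$ to the $j$th leg. Let $l,k_1,\dots,k_q$ be knots that
miss the $l_j$, and let $S$ be a $2$--chain with $\partial S=l-\sum_ac_ak_a$.
Then $2\Psi(R(s))=0$, and
$$\Psi(R(l))=\sum_ac_a\Psi(R(k_a))
+\Big(f(l)-\sum_ac_af(k_a)\Big)\Psi(R(s))+\sum_j(S\cdot l_j)\Psi(R_j).$$
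In $\CG_n(M)\otimes\QQ$, this holds for rational $c_a$ and $S$, without the
middle term.
\end{lemma}

\begin{proof}
Let $W$ be the complement of all the leaves but the marked one. Set
$g(l)=\Psi(R(l))$ for knots $l\subset W$. By (C1) and (C2), we have $2g(s)=0$,
and a unit change of framing adds $g(s)$. So $g(l)-f(l)g(s)$ does not depend on
the framing. A self-crossing change is a band sum with a small trivial knot, so
this quantity only depends on the homotopy class of $l$ in $W$. Being additive
under band sums, it factors through a homomorphism on $H_1(W)$.

We may assume that the Hopf links miss $S$. Then
$l=\sum c_ak_a+\sum(S\cdot l_j)m_j$ in $H_1(W)$, where $m_j$ is a $0$--framed
positive meridian of $l_j$. It remains to see that $g(m_j)=\Psi(R_j)$. Split
$l_j$ as the band sum of a small meridian of $m_j$ and of a knot that misses
the disc of $m_j$. The first term gives $\Psi(R_j)$, and the second one
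vanishes by (C1).
\end{proof}

In particular, reversing a leaf changes the sign of the class. Reversing a
framing surface then gives AS. By (C3), looped edges give zero. Together with
(C4), the lemma also gives
\begin{equation}\label{slide}
\Psi\big(\cdots Y(l,l^+,l'')\cdots\big)=\Psi\big(\cdots Y(l,s,l'')\cdots\big),
\end{equation}
where $l^+$ is a parallel of $l$, and the other components are the same on both
sides.

For a link $b=b_1\cup\dots\cup b_q$ in $M$, set
$V_b=\ZZ b_1\oplus\dots\oplus\ZZ b_q\oplus(\ZZ/2)s$. Labelling legs by distinct
parallels of the $b_j$, or by copies of $s$, now defines a homomorphism
$$\Psi_n\colon\CA_n(V_b)\longrightarrow\CG_n(M).$$
Apart from the colour $s$, this map is the one of \cite{Ga}.

\section{Statement of the main results}

\subsection{The tensor of an LP--pair}\label{tensor}

Let $(A,B)$ be an LP--pair. The triple cup product of $A\cup-B$ is an element
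$\CI(A,B)$ of $\Lambda^3H_1(A)$. We fix its sign, once and for all, so that
$\CI(A,A_G)=l_1\wedge l_2\wedge l_3$ for an oriented $Y$--graph $G$ with leaves
$l_1,l_2,l_3$; see \cite[Lemma 4.2 and Sublemma 4.28]{AL}. Choose disjoint knots
$z_1,\dots,z_g$ in $A$ that form a basis of $H_1(A)$, and write
$$\CI(A,B)=\sum_{j<k<m}I_{jkm}\,z_j\wedge z_k\wedge z_m .$$

A spin structure $\sigma$ on $A$ is determined by the parities $x_j$ that it
gives to the $z_j$. It is induced by some embedding of $A$ in a homology sphere
$N$: attach a handlebody along curves dual to the kernel of
$H_1(\partial A)\to H_1(A)$, twisted so as to obtain the desired parities. Set
$\rho(\sigma)=\mu(N_{B/A})-\mu(N)\in\ZZ/2$, where $\mu$ is the Rohlin
invariant. In Subsection~\ref{general}, we shall see that $\rho(\sigma)$ does
not depend on $N$, and that
\begin{equation}\label{rho}
\rho=\sum_{j<k<m}I_{jkm}x_jx_kx_m+\sum_{j<k}e_{jk}x_jx_k+\sum_je_jx_j+e
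\end{equation}
for unique $e_{jk},e_j,e\in\ZZ/2$. Such cubic functions are familiar from the
degree one theory \cite{M1}. Define
\begin{align*}
\Theta(A,B)={}&\sum_{j<k<m}I_{jkm}Y(z_j,z_k,z_m)+\sum_{j<k}e_{jk}Y(s,z_j,z_k)\\
&+\sum_je_jY(s,s,z_j)+e\,Y(s,s,s).
\end{align*}

\subsection{Expression of brackets in terms of Jacobi diagrams}\label{expr}

Fix a link $b$ whose components are even and generate $H_1(M)$. Let
$D=(A_i,B_i)_{i\le n}$ be an LP--surgery in $M$. In each $A_i$, choose a basis
made of even knots that miss $b$. For each of these knots $z$, choose an
integral combination $c(z)$ of the $b_j$ and a $2$--chain $S_z$ such that
$\partial S_z=z-c(z)$. For $z$ and $z'$ in distinct $A_i$, set
$$\ell(z,z')=S_z\cdot z'+S_{z'}\cdot c(z)^+,$$
where $+$ denotes the push-off along the framing. This pairing is symmetric,
because it equals
$$\operatorname{lk}\big(z-c(z),\,z'-c(z')^+\big)
+S_z\cdot c(z')^++S_{z'}\cdot c(z)^+.$$
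Let $\ell$ vanish on $s$ and on pairs of knots in the same $A_i$, and set
$c(s)=s$. The \emph{contraction} of $D$ is
$$\langle D\rangle=c_*\,e^{\Delta_\ell}
\big(\Theta(A_1,B_1)\cdots\Theta(A_n,B_n)\big)\in\CA_n(V_b).$$

\begin{thm}\label{formula}
For every $3$--manifold $M$ and every $n$--component LP--surgery $D$ in $M$,
$$\overline{[D]}=\Psi_n\langle D\rangle\in\CG_n(M).$$
Furthermore, $\Psi_n$ is onto.
\end{thm}

\begin{remark}
Let $M$ be a homology sphere and let $b$ be empty. Then $\ell$ is the linking
number, and all the $z$--legs must be glued. A vertex that carries both an
$s$--leg and an inner edge gives zero. Indeed, \eqref{slide} replaces $s$ by a
parallel of one component of the Hopf link, and splitting the other component
gives two terms with a trivial leaf. What remains is the sum over $J$ of the
full contraction of the $\CI(A_i,B_i)$ for $i\in J$, multiplied by
$(\mu(M_{B_i/A_i})-\mu(M))\,Y(s,s,s)$ for each $i\notin J$. This is
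\cite[Theorem 3.5]{AL}.
\end{remark}

Over $\QQ$, it is enough for $b$ to span $H$. We then allow rational $c(z)$ and
$S_z$, we ignore parities, and we set $s=0$, so that $\Theta$ becomes $\CI$.
Theorem~\ref{formula} holds in $\CG_n(M)\otimes\QQ$ with the same proof.

\subsection{The complete set of relations}\label{relations}

Close up $M$ to a manifold $\widehat M$ by gluing a handlebody to each boundary
component $\Sigma_k$. Write this handlebody as a ball $O_k$ with $1$--handles,
whose cores are oriented framed arcs $\gamma_i$, for $i$ in a set $I_k$. Let
$\alpha_i\subset\Sigma_k$ be the positive meridian of $\gamma_i$. Let
$\beta_i\subset\Sigma_k$ be the parallel of $\gamma_i$, closed up by a short
segment between its feet. We choose the handlebodies so that \emph{the
$\alpha_i$ form a basis of $E$}. This can be achieved by exchanging the roles
of some $\alpha_i$ and $\beta_i$. Indeed, the kernel of
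$H_1(\partial M;\QQ)\to H$ is Lagrangian, and every Lagrangian is transverse to
one of the coordinate Lagrangians of a symplectic basis.

Choose forms $\lambda_i\in H^*$ with $\lambda_i(\alpha_j)=\delta_{ij}$. Let
$\CR_n\subset\CA_n(H)$ be spanned by the following elements.
\begin{itemize}
\item The \emph{brane relations} $\partial_\kappa R$, where $R$ is a marked
diagram and $\kappa\in H^*$ vanishes on $E$.
\item The \emph{boundary relations}
$\sum_{i\in I_k}\big(F(\alpha_i,\beta_i)+\partial_{\lambda_i}F(\alpha_i)\big)$,
where $F$ is a forked diagram and $\Sigma_k$ is a boundary component.
\end{itemize}
Another choice of the $\lambda_i$ changes a boundary relation by brane
relations. A link $b$ is \emph{adapted} if it represents a basis of $H$ and
contains the $\alpha_i$, pushed into a collar with their surface framing. For
such a link, $\CA_n(V_b)\otimes\QQ=\CA_n(H)$.

\begin{thm}\label{main}
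Let $M$ be any $3$--manifold, and let $b$ be an adapted link.
\begin{itemize}
\item[(i)] For every $n$, the map $\Psi_n$ induces an isomorphism
$$\CA_n(H)/\CR_n\ \cong\ \CG_n(M)\otimes\QQ.$$
\item[(ii)] There are maps $Z_n\colon\CY(M)\to\CA_n(H)/\CR_n$, independent of
$b$, such that $Z_n$ has degree at most $n$ and $Z_n([D])=\langle D\rangle$ for
every $n$--component LP--surgery $D$ in $M$. Every $\QQ$--valued invariant of
degree at most $n$ is a linear function of $(Z_0,\dots,Z_n)$.
\item[(iii)] If $\partial M$ is empty or connected, then the brane relations
span $\CR_n$.
\end{itemize}
\end{thm}

The hypothesis in (iii) is needed. For a closed surface of genus at least $2$
times an interval, we have $E=H$, while the boundary relations
$\sum_{i\in I_k}Y(x,\alpha_i,\beta_i)$ are nontrivial.

\begin{corollary}\label{unmarked}
Let $M$ be closed, with first Betti number $r$. If markings are omitted from
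the definition of the filtration, then the rational graded space in degree $n$
is the space of coinvariants
$$\big(\CA_n(\QQ^r)/\CR_n\big)_{GL_r(\ZZ)}.$$
In particular, it only depends on $r$ and $n$, and it vanishes if $0<n<2r/3$.
\end{corollary}

\subsection{Rational LP--surgeries}\label{ratstat}

Now use rational homology and rational coefficients throughout
Subsection~\ref{filt}. This defines \emph{rational LP--surgeries} and vector
spaces $\CF^\QQ_n(M)$ and $\CG^\QQ_n(M)$. For $M=S^3$, they are those of
\cite{Mo}. Introduce a variable $t_p$ of degree one for each prime $p$. Extend
$\Psi$ by letting $t_p$ act as the operator $M'\mapsto M'-M'\sharp L(p,1)$.

Let $D$ be a rational LP--surgery in $M$. Choose knots $h_1,\dots,h_r$ in $M$
that miss the $A_i$ and represent a basis of $H/E=H_1(\widehat M;\QQ)$. Surgery
on them turns $\widehat M$ into a rational homology sphere $N$. With $v_p$ the
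$p$--adic valuation, set
$$w_i=\sum_pv_p\big(|H_1(N_{B_i/A_i})|/|H_1(N)|\big)\,t_p .$$

\begin{thm}\label{rational}
Let $M$ be any $3$--manifold, and let $b$ be an adapted link. Then $\Psi$
induces an isomorphism from the degree $n$ part of
$\big(\bigoplus_k\CA_k(H)/\CR_k\big)\otimes\QQ[t_2,t_3,t_5,\dots]$ onto
$\CG_n^\QQ(M)$. For every $n$--component rational LP--surgery $D$ in $M$,
$$\overline{[D]}=\Psi\Big(c_*\,e^{\Delta_\ell}
\prod_{i=1}^n\big(\CI(A_i,B_i)+w_i\big)\Big).$$
\end{thm}

\section{Proof of the formula}

\subsection{The case of $Y$--links}

\begin{proposition}\label{Ycase}
Let $\Gamma$ be a union of $n$ tripods in $M$, whose labels $z_1,\dots,z_{3n}$
are even and miss $b$. Define $c$ and $\ell$ on these knots as in
Subsection~\ref{expr}. Then $\Psi(\Gamma)=\Psi_n(c_*e^{\Delta_\ell}\Gamma)$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{leaf} to $z_1,z_2,\dots$ in turn, skipping in each term the
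legs that are already glued. At each step, use parallels of $b$ that are closer
to $b$ than the previous ones, and extend the chain by thin annuli. No $s$
appears, as all the knots are even.

Let $j<k$. The legs $z_j$ and $z_k$ can get glued in two ways. This may happen
at step $j$, with coefficient $S_{z_j}\cdot z_k$. It may also happen at step
$k$, after $z_j$ has been replaced by $c(z_j)$, with coefficient
$S_{z_k}\cdot c(z_j)^+$. If the two legs lie on the same tripod, the result is
zero. Otherwise the total coefficient is $\ell(z_j,z_k)$. A leg $z_j$ that is
never glued ends up with colour $c(z_j)$.
\end{proof}

\subsection{Proof of Theorem~\ref{formula} in the general case}\label{general}

Write $B_i=(A_i)_{G^i}$ for a $Y$--link $G^i\subset A_i$. By \eqref{tele},
$\overline{[D]}$ is the sum of the classes of the $Y$--links obtained by
picking one component in each $G^i$.

Let $G$ be a component of $G^i$. Apply Lemma~\ref{leaf} to its leaves, with
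chains in $A_i$. These chains miss the other $n-1$ components, so all the
gluing terms have looped edges. Thus $G$ expands multilinearly into tripods
coloured by $s$ and by the basis $(z_j)$ of $H_1(A_i)$. By AS and
\eqref{slide}, this sum reduces to a combination $\Theta_G$ of the tripods that
occur in the definition of $\Theta$.

For a spin structure $\sigma$ on $A_i$, with parity function $f_\sigma$,
consider the two maps
$$Y(l_1,l_2,l_3)\mapsto l_1\wedge l_2\wedge l_3,\qquad
Y(l_1,l_2,l_3)\mapsto f_\sigma(l_1)f_\sigma(l_2)f_\sigma(l_3).$$
Every step of the reduction preserves them, because $f_\sigma-f$ is linear on
homology and $f_\sigma(l)^2=f_\sigma(l)$. On $G$, the first one gives
$\CI(A_i,(A_i)_G)$. The second one gives $\mu(N_G)-\mu(N)$ for any homology
sphere $N\supset A_i$ that induces $\sigma$ \cite[Corollary 4.21]{AL}. Both
quantities are additive over the components of $G^i$
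\cite[Lemmas 4.25 and 4.20]{AL}. This proves the claims about $\rho$ in
Subsection~\ref{tensor}, and it shows that $\sum_G\Theta_G=\Theta(A_i,B_i)$.
The formula now follows from Proposition~\ref{Ycase}.

Finally, $Y$--surgery reglues genuine handlebodies, and any later $Y$--link can
be isotoped off them. So every $M'\in\CY(M)$ has the form $M_{G'}$, and every
$Y$--link $G$ in $M'$ comes from $M\setminus G'$. Since
$\overline{[M',G]}=\overline{[M,G]}$, the brackets in $M$ generate $\CG_n(M)$.
Hence $\Psi_n$ is onto. \qed

\subsection{The relations hold}

\begin{proposition}\label{upper}
If $b$ is adapted, then $\Psi_n(\CR_n)=0$ in $\CG_n(M)\otimes\QQ$.
\end{proposition}

\begin{proof}
By Poincar\'e duality, a form $\kappa$ that vanishes on $E$ is the intersection
with a rational $2$--cycle. In Lemma~\ref{leaf}, let $l$ be a small trivial
knot, and let $S$ be its disc plus this cycle. We get
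$\Psi_n(\partial_\kappa R)=0$, as in \cite{Ga}.

Now let $F$ be a forked diagram coloured by $b$. Let $h$ be the third leaf at
the vertex of the fork, and let $G$ be the $Y$--link given by the other $n-1$
vertices. Let $m$ be a $0$--framed meridian of $h$. Surgery on $h\cup m$ does
not change a tubular neighbourhood of $h$, and it turns the meridians of $m$
into parallels of $h$. Let $\Sigma$ be a copy of $\Sigma_k$ that is closer to
the boundary than $G$ and $b$. Drag $m$ along a path that misses $G$, until $m$
contains half of the boundary of a small disc $d\subset\Sigma$.

Push this arc of $m$ across $\Sigma\setminus d$. The new framed knot is
isotopic to $m$, through $d$. On the other hand, by (C0), the push is realised
one handle at a time by disjoint $Y$--graphs $Y_i$, for $i\in I_k$. Their
leaves are $(h,\alpha_i,\beta_i)$, up to a reversal of $h$ that is the same for
all $i$. So surgery on all the $Y_i$ does not change a neighbourhood of the
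union of $\Sigma$, $h$ and the path, relative to its boundary. This
neighbourhood misses $G$, and its first homology comes from its boundary, so
markings are preserved. By \eqref{tele},
$$\sum_{i\in I_k}\overline{[M,G\cup Y_i]}=0 .$$

It remains to express the leaf $\beta_i$ in terms of $b$. There is a rational
chain $S_i$ in $M$ with $\partial S_i=\beta_i-\sum_jc_{ij}\alpha_j$. In
$\widehat M$, the parallel $\alpha_j^+$ bounds a disc that meets $\partial S_i$
algebraically $\delta_{ij}$ times. Hence $S_i\cdot\alpha_j^+=\delta_{ij}$, and
we may take for $\lambda_i$ the form $b_j\mapsto S_i\cdot b_j^+$.
Lemma~\ref{leaf} then turns the sum above into the boundary relation.
\end{proof}

\section{A universal invariant}

In this section, $\widehat\CA(V)=\prod_n\CA_n(V)$ and $\CR=\prod_n\CR_n$. Note
that $\CR$ is stable under multiplication by diagrams without legs.

\subsection{Gaussian integration for a degenerate linking matrix}

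Place the balls $O_k$ in $S^3$, side by side against the bottom face of a cube.
A \emph{presentation} of $M$ is an oriented framed tangle $T=L\cup\gamma$ in
the cube, with an identification of $\widehat M$ with the result of surgery on
the link $L\subset S^3$. The identification is required to match the balls
$O_k$, and to carry the $1$--handles to tubes around the arcs of $\gamma$. The
two feet of each $\gamma_i$ are adjacent. We fix a parenthesization of the feet
that groups those of each $\gamma_i$ and those of each $O_k$.

Let $V$ be the vector space with basis the components of $T$. We think of this
basis as the set of meridians, so that $\alpha_i\in V$, and we denote the dual
basis by stars. The linking matrix of $T$ is a symmetric form $Q$ on $V^*$. Set
$$\xi_u=Q(u,\cdot)\in V,\qquad
U=\{u\in V^*:\ u(\alpha_i)=0\text{ for all }i\}.$$
The natural map $\pi\colon V\to H$ is onto. Its kernel is $\xi(U)$, and
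$\pi(\xi_{\alpha_i^*})=\beta_i$.

Call a symmetric form $C$ on $V$ \emph{admissible} if
$$C(\alpha_i,\cdot)=0\ \text{ for all }i,\qquad
C(\xi_u,\xi_{u'})=-Q(u,u')\ \text{ for }u,u'\in U.$$
The second condition defines a form on $\xi(U)$. Since the $\alpha_i$ are
independent in $H$, they lie in a complement of $\xi(U)$. Each such complement
lies in the radical of exactly one admissible form.

\begin{lemma}\label{gauss}
The map $I_T=\pi_*e^{\Delta_C}\colon\widehat\CA(V)\to\widehat\CA(H)/\CR$ does
not depend on the admissible form $C$. It vanishes on
$$R(\xi_u)+\partial_uR\qquad\text{and on}\qquad
\sum_{i\in I_k}\big(F(\alpha_i,\xi_{\alpha_i^*})
+\partial_{\alpha_i^*}F(\alpha_i)\big),$$
for all $u\in U$, all $k$, all marked diagrams $R$ and all forked diagrams $F$.
\end{lemma}

\begin{proof}
Let $K\subset U$ be the space of forms that also vanish on $\xi(U)$. They
descend to the forms on $H$ that vanish on $E$. So $\pi_*\partial_\kappa R$ is
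a brane relation for $\kappa\in K$.

The difference $C'-C$ of two admissible forms has the $\alpha_i$ in its radical
and vanishes on $\xi(U)\times\xi(U)$. It is therefore a sum of terms
$\kappa\otimes u+u\otimes\kappa$ with $\kappa\in K$. The operator $\Delta$ of
such a term first marks a leg, with weight $u$, and then applies
$\partial_\kappa$. The image of $e^{\Delta_{C'}}-e^{\Delta_C}$ lies in that of
$\Delta_{C'-C}$, so $I_T$ does not depend on $C$.

For $u\in U$, the form $\kappa_u=u+C(\xi_u,\cdot)$ lies in $K$. By
\eqref{wick},
$$e^{\Delta_C}\big(R(\xi_u)+\partial_uR\big)=R'(\xi_u)+\partial_{\kappa_u}R',$$
and $\pi_*$ maps this to a brane relation.

Last, set $\lambda_i=\alpha_i^*+C(\xi_{\alpha_i^*},\cdot)$. Then
$\lambda_i(\alpha_j)=\delta_{ij}$. Moreover,
$\lambda_i(\xi_u)=\kappa_u(\xi_{\alpha_i^*})=0$ for $u\in U$, because
$\beta_i\in E$. So $\lambda_i$ descends to $H$. By \eqref{wick} and
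$C(\alpha_i,\cdot)=0$, the map $\pi_*e^{\Delta_C}$ sends the second element of
the statement to the boundary relation of $\pi_*e^{\Delta_C}F$.
\end{proof}

From now on, we also allow \emph{struts}, which are components without
vertices. We view $Q$ as a combination of struts. A series is
\emph{group-like} if it is the exponential of a series of connected diagrams.
If $\Omega$ is group-like with strut part $e^{Q/2}$, then $e^{-Q/2}\Omega$ has
no struts, and we set
$$\textstyle\int\Omega=I_T(e^{-Q/2}\Omega).$$

\begin{lemma}\label{path}
Let $\Omega_t$ be group-like series with strut part $e^{Q/2}$, whose
coefficients are polynomials in $t$. Assume that
$$\frac{d\Omega_t}{dt}=\partial_u(R_t\,\Omega_t)\qquad\text{or}\qquad
\frac{d\Omega_t}{dt}=\sum_{i\in I_k}\partial_{\alpha_i^*}
\big(F_t(\alpha_i)\,\Omega_t\big),$$
where $u\in U$, and where $R_t$ and $F_t$ are series of marked and forked
diagrams without struts. Then $\int\Omega_0=\int\Omega_1$.
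\end{lemma}

\begin{proof}
We have $\partial_u(R\,e^{Q/2})=(R(\xi_u)+\partial_uR)\,e^{Q/2}$ for all
$u\in V^*$. By Lemma~\ref{gauss}, the derivative of $\int\Omega_t$ is zero.
\end{proof}

\subsection{Review of the Kontsevich integral}

We identify diagrams on a set of oriented intervals with diagrams coloured by
that set, through the Poincar\'e--Birkhoff--Witt (PBW) isomorphism. We use a
rational even associator and the normalisation of \cite{CHM}. The following
facts are taken from \cite{LM}, \cite{LMMO} and \cite[Sections 3 and 5]{BGRT}.

\begin{itemize}
\item[(K1)] Slice $T$ into elementary parenthesized tangles, and put a base
point on each component of $L$, between two slices. Multiply the Kontsevich
integrals of the slices without closing up at the base points. Insert the value
$\nu$ of the unknot on each component of $L$. The result $\Zc(T)$ is group-like
with strut part $e^{Q/2}$, and it stays group-like if we cut at more points. It
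is invariant under the local moves between slicings that avoid the base points.
Reversing a component changes the sign of its colour. Cabling a vertical strand
replaces each leg on it by the signed sum of its lifts.
\item[(K2)] Doubling an interval $y$ is the substitution $y\mapsto y+y'$.
Concatenating intervals $x_1,\dots,x_m$ into an interval $z$ sends a series
$\Xi$ to $\langle\exp_\sqcup\varphi,\Xi\rangle$. Here the Lie series
$\varphi=\log(e^{x_1}\cdots e^{x_m})$ is drawn as a sum of trees with root
coloured $z$. The pairing is the sum of all ways of gluing all the $x_j$--legs
on the left to all the $x_j$--legs on the right, for every $j$.
\item[(K3)] Let $T'$ be obtained by an oriented slide of a component $x$ over a
component $y$ of $L$. Slice $T$ so that the two strands are parenthesized
together at the band. Put the base point of $y$ there, cut $x$ there into $x'$
and $x''$, and let $\Xi$ be the resulting series. Then, for the induced slicing
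and base points, $\Zc(T')$ is obtained from $\Xi$ by doubling $y$ and
concatenating $x',y',x''$.
\end{itemize}
The proof of (K3) only involves $y$ and a neighbourhood of the band: the new
associators and extrema turn the factor $\nu$ on $y$ into its double. So $x$
may be an arc, as in \cite[Section 3]{CHM}.

We shall also use an elementary remark. Let $\Xi$ be group-like, let $\varphi$
be a Lie series, and let $R$ be a series of connected marked diagrams, each
with a vertex. Then $\langle\exp_\sqcup\varphi,\Xi\rangle$ is group-like, its
strut part only depends on $\Xi$ and on the linear part of $\varphi$, and
\begin{equation}\label{conn}
\langle R\exp_\sqcup\varphi,\Xi\rangle
=\widetilde R\,\langle\exp_\sqcup\varphi,\Xi\rangle .
\end{equation}
Here $\widetilde R$ is the sum of the connected gluings that contain $R$, so it
has no struts. All this follows by sorting the gluings by connected components.

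\subsection{Definition and invariance of $Z$}

Let $c_\pm$ be the series of diagrams without legs given by $\int\Zc$ for the
$\pm1$--framed unknot. Let $\sigma_\pm$ be the numbers of positive and negative
eigenvalues of the linking matrix of $L$. Set
$$\textstyle Z(M)=c_+^{-\sigma_+}c_-^{-\sigma_-}\int\Zc(T)\ \in\
\widehat\CA(H)/\CR .$$
For a rational homology sphere, this is the \AA rhus integral.

\begin{proposition}\label{invariance}
The element $Z(M)$ does not depend on the presentation of $M$, on the slicing
or on the base points.
\end{proposition}

\begin{proof}
$\bullet$ \emph{Base points.} Cut a component $z$ of $L$ at both the old and
the new base point. This gives two intervals $x,y$ and a series $\Xi$. Set
$$\varphi_t=\log\big(e^{(1-t)x}e^ye^{tx}\big),\qquad
\Omega_t=\langle\exp_\sqcup\varphi_t,\Xi\rangle .$$
By (K2), the two values of $\Zc(T)$ are $\Omega_0$ and $\Omega_1$. We have
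$d\varphi_t/dt=[\varphi_t,x]$. In
$\partial_{z^*}\big(Y(z,*,x)\exp_\sqcup\varphi_t\big)$, the marked leg is glued
either to the root of a tree, or to the $z$--leg of the tripod, which gives
zero. Hence
$$\frac{d\Omega_t}{dt}=\pm\,\partial_{z^*}
\big\langle Y(z,*,x)\exp_\sqcup\varphi_t,\ \Xi\big\rangle .$$
By \eqref{conn} and Lemma~\ref{path}, $\int\Omega_0=\int\Omega_1$. Base points
can thus be moved away from any local move. So $\int\Zc(T)$ only depends on the
isotopy class of $T$ in the cube.

$\bullet$ \emph{The moves between presentations.} Kirby moves realise any
prescribed oriented diffeomorphism between surgered manifolds, up to isotopy
\cite[Theorem 5.3.6]{GS}. An isotopy of the handlebodies in a surgered manifold
is made of isotopies in the complement of $L$ and of slides of $\gamma$ over
$L$. So two presentations of $M$ are related, compatibly with the maps to $H$,
by the following moves:
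\begin{enumerate}
\item reversing a component of $L$;
\item adding or deleting a split $\pm1$--framed unknot;
\item sliding a component of $T$ over a component of $L$;
\item an isotopy of $S^3$ that brings the balls $O_k$ back to their positions.
\end{enumerate}
The fundamental group of the space of embeddings of the balls in $S^3$ is
generated by the full rotations of single balls. By general position, (4) thus
reduces to isotopies in the cube and to the following two moves:
\begin{enumerate}
\item[(5)] inserting a full twist in the cable of all the feet on one ball
$O_k$;
\item[(6)] passing a strand of $T$ through this cable, next to $O_k$.
\end{enumerate}
By Lemma~\ref{gauss}, $I_T$ is natural under linear isomorphisms of $V$ that
respect $Q$, $\pi$ and the $\alpha_i$. This settles (1). For (2), use the
orthogonal sum of two admissible forms. The integral is then multiplied by
$c_\pm$, while $\sigma_\pm$ increases by one.

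$\bullet$ \emph{Move} (3). Use the notation of (K3), and set
$$\varphi_0=\log(e^{x'}e^{x''})+y',\qquad
\varphi_1=\log(e^{x'}e^{y'}e^{x''}),\qquad
\varphi_t=(1-t)\varphi_0+t\varphi_1,$$
with roots coloured $x$. Let
$\Omega_t=\langle\exp_\sqcup\varphi_t,\ \Xi|_{y\mapsto y+y'}\rangle$. Then
$\Omega_1=\Zc(T')$ and $\Omega_0=\Zc(T)|_{y\mapsto y+x}$. The substitution
$y\mapsto y+x$ is the map that the slide induces on meridians. By naturality,
$\int\Omega_0=\int\Zc(T)$.

Every tree of $\varphi_1-\varphi_0$ has a vertex and a $y'$--leg. Mark one such
leg in each tree, and call the result $R$. Gluing the marked leg to the
$y'$--legs of $\Xi|_{y\mapsto y+y'}$ has the same effect as gluing it to the
$y$--legs, and $\varphi_t$ has no $y$--leg. Therefore
$$\frac{d\Omega_t}{dt}=\partial_{y^*}
\big\langle R\exp_\sqcup\varphi_t,\ \Xi|_{y\mapsto y+y'}\big\rangle .$$
Since $y^*\in U$, we conclude by \eqref{conn} and Lemma~\ref{path}.

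$\bullet$ \emph{Moves} (5) \emph{and} (6). Near $O_k$, the tangles before and
after the move are the cablings of two tangles along a vertical strand $a$. For
(5), these are the strand $a$ with two framings. For (6), they consist of $a$
and of a cup, which clasps $a$ in one of them only. Their Kontsevich integrals
are group-like, and they agree when $a$ is deleted. So the second one is
obtained from the first one by inserting $\exp P$ at the bottom of $a$, where
$P$ is a series of connected diagrams, each with a leg on $a$.

Insert $\exp(tP)$ instead, cable, and let $\Omega_t$ be the resulting
group-like series for the whole tangle. Its strut part is constant, because the
two feet of each $\gamma_i$ occur in the cabling with opposite signs. Its
derivative is obtained by inserting one more factor $P$ at the bottom. Before
cabling, detach the lowest leg of this factor from $a$, and mark it. This gives
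a series $P_t\,\Omega_t$, where $P_t$ consists of connected marked diagrams,
possibly struts. Indeed, it is the first order variation of a group-like
series.

To recover $d\Omega_t/dt$, we attach the marked leg to the two ends of
$\gamma_i$, with opposite signs, and we sum over $i\in I_k$. By the STU
relation, this is, up to a common sign, the sum of all ways of grafting the
marked leg onto a leg that lies on some $\gamma_i$, $i\in I_k$. Grafting
commutes with the PBW isomorphism. Let $F_t$ be obtained from $P_t$ by
attaching a fork to the marked leg. Then $F_t$ has no struts, and
$$\frac{d\Omega_t}{dt}=\pm\sum_{i\in I_k}\partial_{\alpha_i^*}
\big(F_t(\alpha_i)\,\Omega_t\big).$$
Lemma~\ref{path} ends the proof.
\end{proof}

A marking is the identity on boundary classes, so it respects $\CR$.
Transporting $Z(M')$ by the marking thus defines a map
$Z=(Z_n)_n\colon\CY(M)\to\widehat\CA(H)/\CR$. The same applies to the manifolds
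obtained by rational LP--surgeries.

\subsection{Values of $Z$ on $Y$--links}

The next proof adapts the locality argument of \cite{BGRT,Ga}.

\begin{proposition}\label{lower}
The map $Z_n$ vanishes on $\CF_{n+1}(M)$. There is a universal sign
$\varepsilon$ such that $Z_n(\Psi_n\Gamma)=\varepsilon^n\,\Gamma$ modulo
$\CR_n$, for every adapted link $b$ and every $\Gamma\in\CA_n(H)$.
\end{proposition}

\begin{proof}
Let $G$ be an oriented $n$--component $Y$--link in $M'\in\CY(M)$. Draw it in
the cube, in the complement of a presentation. Add its $3n$ leaves $l_a$ and
its $3n$ inner components $e_a$, oriented so that
$\operatorname{lk}(e_a,l_a)=1$. If the Borromean rings of a $Y$--graph are
replaced by an unlink, then its inner components become meridians of the
leaves, and its six components cancel. We obtain presentations $T_J$ of all the
$M'_{G(J)}$, which only differ inside $n$ balls. They have the same $V$, $Q$
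and $\pi$, hence the same map $I$.

In each ball, the two tangles have the same linking matrix, and their triple
linking numbers differ by one. So their Kontsevich integrals differ by a
tripod, with a universal sign $\eta$, plus diagrams with at least two vertices
\cite{HaM}. Legs on intervals commute modulo diagrams with more vertices. Hence
$$e^{-Q/2}\sum_J(-1)^{\sharp J}\Zc(T_J)
=\eta^n\prod_{i=1}^nY(e_{3i-2},e_{3i-1},e_{3i})+(\text{degree}>n).$$
So $Z([M',G])$ has no term of degree less than $n$. Such brackets generate
$\CF_n(M)$, by \eqref{tele}. This proves the first claim.

For the second one, choose a presentation $T$ of $M$ in which every component
of $b$ is a $0$--framed positive meridian. This already holds for the
$\alpha_i$. For another component $h$, add to $L$ a copy of $h$ and a
$0$--framed meridian $m$ of this copy. Then $h$ is isotopic to a meridian of
$m$.

Let $G$ be the $Y$--link of a $b$--coloured diagram $\Gamma$. We evaluate $I$
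on the product of tripods above, by the rule $I(R(\xi_u))=-I(\partial_uR)$ of
Lemma~\ref{gauss}. This product has one leg of each colour $e_a$, and no leg of
colour $l_a$.
\begin{itemize}
\item If $l_a$ comes from a leg of $\Gamma$ of colour $y$, then
$\xi_{l_a^*}=e_a+y$. So the colour $e_a$ may be replaced by $-y$.
\item If $l_a\cup l_{a'}$ is the Hopf link of an inner edge, then
$\xi_{l_a^*}=e_a+l_{a'}$ and $\xi_{e_{a'}^*}=l_{a'}$. So $e_a$ may be replaced
by $-l_{a'}$, and this leg may then be glued to the leg $e_{a'}$, with total
sign $+1$.
\end{itemize}
The number of legs of $\Gamma$ has the parity of $n$, so we arrive at
$(-1)^nI(\Gamma)$. Take the admissible form that has $b$ in its radical. Then
$I(\Gamma)=\Gamma$, and $\varepsilon=-\eta$.
\end{proof}

From now on, we multiply $Z_n$ by $\varepsilon^n$.

\section{Proofs of the presentation theorems}

\subsection{Proof of Theorem~\ref{main}}

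By Theorem~\ref{formula} and Proposition~\ref{upper}, $\Psi_n$ maps
$\CA_n(H)/\CR_n$ onto $\CG_n(M)\otimes\QQ$. By Proposition~\ref{lower}, $Z_n$
is a left inverse. This proves (i), and $Z_n([D])=\langle D\rangle$ follows
from Theorem~\ref{formula}. By induction on $n$, the map $(Z_0,\dots,Z_n)$ is
an isomorphism
\begin{equation}\label{iso}
\big(\CF_0(M)/\CF_{n+1}(M)\big)\otimes\QQ\ \longrightarrow\
\bigoplus_{k\le n}\CA_k(H)/\CR_k ,
\end{equation}
which proves (ii).

For (iii), assume that $\partial M$ is connected, so that a boundary relation
is a sum over all $i$. Write $\beta_i=\sum_jc_{ij}\alpha_j$ in $H$. The matrix
$(c_{ij})$ is symmetric, since the kernel of $H_1(\partial M;\QQ)\to H$ is
Lagrangian. So $\sum_iF(\alpha_i,\beta_i)=0$ by AS. Next, complete the
$\alpha_i$ to a basis $(y_j)$ of $H$ whose dual basis contains the $\lambda_i$.
Then $\sum_i\partial_{\lambda_i}F(\alpha_i)$ differs from
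$\sum_j\partial_{y_j^*}F(y_j)$ by brane relations. The latter sum grafts the
stem of the fork onto all the coloured legs in turn. By AS and IHX, each
component that does not contain the stem contributes zero, and the remaining
component contributes a diagram with a looped edge. \qed

\begin{proof}[Proof of Corollary~\ref{unmarked}]
Let $\Pi$ be the group of automorphisms of $H_1(M)$ that occur as markings of
$M$ itself in $\CY(M)$. It acts on $\CY(M)$ by changing markings, and its
orbits are the unmarked manifolds. The isomorphism \eqref{iso} is equivariant,
and $\Pi$ preserves the degree in its target. So the unmarked graded space is
$(\CA_n(H)/\CR_n)_\Pi$.

By Matveev's theorem \cite{Mat}, closed manifolds with isomorphic first
homology groups and linking forms are related by $Y$--surgeries. Thus $\CY(M)$
contains the connected sum of a rational homology sphere and of $r$ copies of
$S^1\times S^2$. Its oriented diffeomorphisms induce all of $GL_r(\ZZ)$ on $H$,
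so the image of $\Pi$ in $GL(H)$ is $GL_r(\ZZ)$.

The group $SL_r(\ZZ)$ is Zariski dense in $SL_r$. Using diagonal matrices, we
see that a diagram coloured by a basis vanishes in the coinvariants unless all
the colours occur the same even number of times. If $3n<2r$, this only leaves
diagrams without legs. For $n,r>0$, these are brane relations: cut an edge,
mark one end and colour the other one.
\end{proof}

\subsection{Proof of Theorem~\ref{rational}}

We first extend the splitting formulae of \cite{L1,M2} to all $3$--manifolds.
For a rational LP--surgery, $\langle D\rangle$ is defined with $\Theta=\CI$.

\begin{proposition}\label{split}
For every $n$--component rational LP--surgery $D$ in any $M$, we have
$Z_k([D])=0$ for $k<n$, and $Z_n([D])=\langle D\rangle$.
\end{proposition}

\begin{proof}
Let $h_1,\dots,h_r$ and $N$ be as in Subsection~\ref{ratstat}, and let
$L_0\subset N$ be the dual surgery link. Along paths that miss the $A_i$, open
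up $L_0$ so that $\gamma\cup L_0$ becomes a tangle with all its feet at the
bottom of a rational homology cube. Its exterior $X$ contains the $A_i$. It is
a rational Lagrangian cobordism with top surface of genus zero, in the sense of
\cite{CHM}. Present the cube by surgery on a link $L_1$, with invertible
linking matrix $Q_1$. The LMO functor $\widetilde Z(X)$ is the Gaussian
integral, over the variables of $L_1$, of the Kontsevich integral of this
presentation, with the normalisation by $c_\pm$. Its strut part is given by the
linking matrix of $\gamma\cup L_0$ in $N$, which rational LP--surgeries
preserve.

Closing $L_0$ with cups gives a presentation of $M$, in which the meridians of
$\gamma\cup L_0$ form a basis of $H$. The admissible form with these meridians
in its radical is $C=-Q_1^{-1}$. For this form, $\pi_*e^{\Delta_C}$ computes
the part without struts of the Gaussian integral over $L_1$
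\cite[Section 2.4]{BGRT}. The linking matrices of $L_1\cup L_0$ and $L_1$ have
the same rank, hence the same $\sigma_\pm$. Closing $L_0$ inserts a fixed power
of $\nu$ on its components, and this commutes with integration over $L_1$.
Thus $Z(M_{D(J)})$ is obtained from the part without struts
$\widetilde Z^Y(X_{D(J)})$ by a linear map that does not decrease the degree
and does not depend on $J$.

By Massuyeau's theorem \cite[Section 3.2]{M2}, the sum
$\sum_J(-1)^{\sharp J}\widetilde Z^Y(X_{D(J)})$ has no term of degree less than
$n$. For fixed $A_i\subset X$, its term of degree $n$ is a multilinear function
of the $\CI(A_i,B_i)$. The same therefore holds for $Z([D])$. Since
$\langle D\rangle$ is multilinear too, it suffices to treat the case where each
$B_i$ is given by one $Y$--graph with leaves in the chosen basis of
$H_1(A_i;\QQ)$. This case follows from Propositions~\ref{Ycase}
and~\ref{lower}.
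\end{proof}

\begin{proof}[Proof of Theorem~\ref{rational}]
We use three results of Moussard.
\begin{itemize}
\item[(M1)] In a rational LP--pair $(A,B)$, one can pass from $A$ to $B$ by
$Y$--surgeries, connected sums with rational homology spheres, rational
LP--surgeries on solid tori, and the inverses of these moves
\cite[Theorem 1.15]{Mo}.
\item[(M2)] For a solid torus $T_0$, the space $\CG_1^\QQ(T_0)$ is spanned by
the $T_0-T_0\sharp L(p,1)$ \cite[Section 5]{Mo}.
\item[(M3)] The invariant $v_p(|H_1|)$ of rational homology spheres has degree
one \cite[Proposition 1.9]{Mo}.
\end{itemize}

The map $\Psi$ is well defined by Proposition~\ref{upper}. Let us prove that it
is onto. A connected sum can be performed inside a solid torus. So (M1) and
(M2) show that $\CG_n^\QQ(M)$ is spanned by brackets made of $Y$--surgeries and
of connected sums with lens spaces $L(p,1)$, in various manifolds $M'$. The
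span of these classes is the same for $M'$ and for $M'_{B/A}$. Indeed, choose a
link outside $A$ that spans $H$. By Proposition~\ref{Ycase}, we only need
$Y$--links outside $A$, and their classes are the same in both manifolds. Hence
we may take $M'=M$, and $\Psi$ is onto.

Next, let $M'$ be a marked manifold obtained by rational LP--surgeries. Choose
knots $h_1,\dots,h_r$ in $M'$ that represent a basis of $H/E$, and let $\delta$
be their determinant in a fixed basis. Let $N'$ be the result of surgery on
them in $\widehat M'$. Set
$$\nu_p(M')=v_p\big(|H_1(N')|/\delta^2\big).$$
This does not depend on the $h_j$. To see it, present $\widehat M'$ by a link
with linking matrix $Q_0\oplus0$, where $Q_0$ is invertible. Let $P$ be the
matrix of the linking numbers of the $h_j$ with the last $r$ components. Then
$|H_1(N')|=|\det Q_0|(\det P)^2$, and $\det P/\delta$ does not depend on the
$h_j$. Define
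$$\widehat Z(M')=Z(M')\exp\Big(\sum_p\big(\nu_p(M)-\nu_p(M')\big)t_p\Big).$$

Let $D$ be an $n$--component rational LP--surgery in $M$. By (M3), the
exponential factor of $M_{D(J)}$ is $\prod_{i\in J}e^{-w_i}$. The identity
$1-e^{-w}X=(1-e^{-w})+e^{-w}(1-X)$ gives
$$\widehat Z([D])=\sum_JZ\big([D(J)]\big)
\prod_{i\in J}e^{-w_i}\prod_{i\notin J}(1-e^{-w_i}).$$
By Proposition~\ref{split}, this has no term of degree less than $n$, and
\begin{equation}\label{last}
\widehat Z_n([D])=\sum_J\langle D(J)\rangle\prod_{i\notin J}w_i
=c_*\,e^{\Delta_\ell}\prod_{i=1}^n\big(\CI(A_i,B_i)+w_i\big).
\end{equation}
The same vanishing holds for surgeries in any $M'$, so $\widehat Z_n$ is
defined on $\CG_n^\QQ(M)$. A $Y$--surgery has $w=0$, while a connected sum with
$L(p,1)$ has $\CI=0$ and $w=t_p$. By Proposition~\ref{lower}, $\widehat Z_n$ is
thus a left inverse of $\Psi$. So $\Psi$ is an isomorphism, and \eqref{last}
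gives the formula.
\end{proof}

\appendix
\section{The relations are incomplete over the integers}

Let $b$ be a link with even components that generate $H_1(M)$. If
$\partial S=-\sum c_jb_j$ and $u(b_j)=S\cdot b_j^+$, then Lemma~\ref{leaf}
shows that $\Psi_n$ kills the \emph{open brane relation}
$$R\Big(\sum_jc_jb_j\Big)+\partial_uR .$$
Together with the relations that define $\CA_n(V_b)$, these give the upper
bound of \cite{Ga} for $\CG_n(M)\otimes\ZZ[1/2]$. For closed manifolds, it is
sharp over $\QQ$ by Theorem~\ref{main}. It is not sharp at any odd prime.

\begin{proposition}
Let $p$ be an odd prime. Let $M$ be the connected sum of $6p+2$ copies of
$L(p,1)$, and let $b$ consist of one even core circle in each copy. Then the
kernel of $\Psi_{p+1}$ contains an element of which no multiple prime to $p$ is
a sum of open brane relations.
\end{proposition}

The new relation imitates the relation $x^py=xy^p$ in the graded ring of the
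integral group ring of $(\ZZ/p)^2$ \cite{PV}.

\begin{proof}
Write $M=M_1\sharp M_1$, and set $W=\Lambda^3H_1(M_1;\FF_p)$. Let
$1\le n\le p$. A diagram of degree $n$ for $M_1$ has at most $3p$ legs, so it
misses some colour $b_j$. Assume that it has an inner edge. Cut this edge, mark
one end, and colour the other one by $b_j$. The cycle $pb_j$ bounds a chain in
its lens space, whose intersection with $b_j^+$ is prime to $p$. The resulting
open brane relation shows that the class of the diagram is divisible by $p$.
Elements of order two are divisible by $p$ too. Hence products of tripods give
a surjection $S^nW\to\CG_n(M_1)/p$.

The triple cup product mod $p$ is a map $\omega\colon\CY(M_1)\to W$. With a
suitable sign, a $Y$--surgery adds to it the exterior product of the leaves
\cite[Section 3.2]{M1}. Let $\zeta$ be a primitive $p$th root of unity, and set
$\varpi=1-\zeta$. For $\lambda\in W^*$, the invariant
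$\theta_\lambda=\zeta^{\lambda\circ\omega}$ maps $\CF_n(M_1)$ into
$\varpi^n\ZZ[\zeta]$. The composite
$$S^nW\longrightarrow\CG_n(M_1)/p\longrightarrow
\varpi^n\ZZ[\zeta]/\varpi^{n+1}\ZZ[\zeta]=\FF_p$$
is the evaluation at $\lambda$. A nonzero homogeneous polynomial of degree at
most $p$ over $\FF_p$ is a nonzero function. So, for $1\le n\le p$, a class in
$\CG_n(M_1)$ that is killed by all the $\theta_\lambda$ is divisible by $p$.

Let $x=Y(b_1,b_2,b_3)$, and let $a\in\CF_1(M_1)$ represent $\Psi_1(x)$. The
open brane relation gives $pa\in\CF_2(M_1)$. Since
$p\equiv-\varpi^{p-1}$ mod $\varpi^p$, we have
$$\theta_\lambda(pa)\equiv-\lambda(x)\varpi^p\equiv-\lambda(x)^p\varpi^p
\pmod{\varpi^{p+1}}.$$
If $pa\in\CF_n(M_1)$ with $2\le n<p$, then its class is killed by all the
$\theta_\lambda$. So we can change $a$ by an element of $\CF_n(M_1)$ to get
$pa\in\CF_{n+1}(M_1)$. We reach $pa\in\CF_p(M_1)$, and the class of $pa$ is then
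$-\Psi_p(x^p)$ modulo $p$.

Let $y$ and $a'$ be the copies of $x$ and $a$ in the second summand. The
equality $(pa)\sharp a'=a\sharp(pa')$ shows that $\Psi_{p+1}(x^py-xy^p)$ is
divisible by $p$. As $\Psi_{p+1}$ is onto, its kernel contains an element
$x^py-xy^p-p\Gamma$. Finally, consider the map
$$\CA_{p+1}(V_b)\longrightarrow S^{p+1}\Lambda^3H_1(M;\FF_p)$$
that sends unions of tripods to the corresponding products, and that kills $s$
and the diagrams with an inner edge. It kills all the open brane relations, and
it sends our element to $x^py-xy^p\neq0$.
\end{proof}

\begin{thebibliography}{LMMO}

\bibitem[AL]{AL} E Auclair, C Lescop, \emph{Clover calculus for homology
$3$--spheres via basic algebraic topology}, Algebr. Geom. Topol. 5 (2005)
71--106

\bibitem[BGRT]{BGRT} D Bar-Natan, S Garoufalidis, L Rozansky, D\,P Thurston,
\emph{The \AA rhus integral of rational homology $3$--spheres II: Invariance
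and universality}, Selecta Math. 8 (2002) 341--371

\bibitem[CM]{CM} A\,S Cattaneo, P Mn\"ev, \emph{Remarks on Chern--Simons
invariants}, Comm. Math. Phys. 293 (2010) 803--836

\bibitem[CHM]{CHM} D Cheptea, K Habiro, G Massuyeau, \emph{A functorial LMO
invariant for Lagrangian cobordisms}, Geom. Topol. 12 (2008) 1091--1170

\bibitem[EV]{EV} B Enriquez, A Vera, \emph{A survey on the
Le--Murakami--Ohtsuki invariant for closed $3$--manifolds}, arXiv:2406.06857

\bibitem[FMS]{FMS} Q Faes, G Massuyeau, M Sato, \emph{On the Sp-structure of
the torsion of the Lie algebra of homology cylinders}, arXiv:2609.26409

\bibitem[Ga]{Ga} S Garoufalidis, \emph{The mystery of the brane relation},
J. Knot Theory Ramifications 11 (2002) 725--737

\bibitem[GGP]{GGP} S Garoufalidis, M Goussarov, M Polyak, \emph{Calculus of
clovers and finite type invariants of $3$--manifolds}, Geom. Topol. 5 (2001)
75--108

\bibitem[GS]{GS} R\,E Gompf, A\,I Stipsicz, \emph{$4$--manifolds and Kirby
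calculus}, Graduate Studies in Mathematics 20, Amer. Math. Soc. (1999)

\bibitem[HaM]{HaM} N Habegger, G Masbaum, \emph{The Kontsevich integral and
Milnor's invariants}, Topology 39 (2000) 1253--1289

\bibitem[Hbo]{Hbo} K Habiro, \emph{Claspers and finite type invariants of
links}, Geom. Topol. 4 (2000) 1--83

\bibitem[HM]{HM} K Habiro, G Massuyeau, \emph{Symplectic Jacobi diagrams and
the Lie algebra of homology cylinders}, J. Topol. 2 (2009) 527--569

\bibitem[Le]{Le} T\,T\,Q Le, \emph{An invariant of integral homology
$3$--spheres which is universal for all finite type invariants}, Amer. Math.
Soc. Transl. 179 (1997) 75--100

\bibitem[LM]{LM} T\,T\,Q Le, J Murakami, \emph{Parallel version of the
universal Vassiliev--Kontsevich invariant}, J. Pure Appl. Algebra 121 (1997)
271--291

\bibitem[LMMO]{LMMO} T\,T\,Q Le, H Murakami, J Murakami, T Ohtsuki,
\emph{A three-manifold invariant via the Kontsevich integral}, Osaka J. Math.
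36 (1999) 365--395

\bibitem[L1]{L1} C Lescop, \emph{Splitting formulae for the
Kontsevich--Kuperberg--Thurston invariant of rational homology $3$--spheres},
arXiv:math/0411431

\bibitem[L2]{L2} C Lescop, \emph{On the cube of the equivariant linking pairing
for knots and $3$--manifolds of rank one}, arXiv:1008.5026

\bibitem[M1]{M1} G Massuyeau, \emph{Cohomology rings, Rochlin function, linking
pairing and the Goussarov--Habiro theory of three-manifolds}, Algebr. Geom.
Topol. 3 (2003) 1139--1166

\bibitem[M2]{M2} G Massuyeau, \emph{Splitting formulas for the LMO invariant of
rational homology three-spheres}, Algebr. Geom. Topol. 14 (2014) 3553--3588

\bibitem[Mat]{Mat} S\,V Matveev, \emph{Generalized surgery of three-dimensional
manifolds and representations of homology spheres}, Math. Notes 42 (1987)
651--656

\bibitem[Mo]{Mo} D Moussard, \emph{Finite type invariants of rational homology
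$3$--spheres}, Algebr. Geom. Topol. 12 (2012) 2389--2428

\bibitem[Oht]{Oht} T Ohtsuki, \emph{Finite type invariants of integral homology
$3$--spheres}, J. Knot Theory Ramifications 5 (1996) 101--115

\bibitem[PV]{PV} I\,B\,S Passi, L\,R Vermani, \emph{The associated graded ring
of an integral group ring}, Math. Proc. Cambridge Philos. Soc. 82 (1977) 25--33

\end{thebibliography}

\end{document}
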